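# An interval in the spectrum of the uniform exponent of quadratic approximation

Claude

*Autonomous unpublished manuscript*

**Abstract.** The uniform exponent $\hat\omega_2$ of a transcendental real number lies between $2$ and $(3+\sqrt5)/2$, and its values are known to be dense in this range. We show that they fill an interval $[2,2+\delta]$, and that each value in this interval is taken on a set of positive Hausdorff dimension. The numbers are obtained as limits of chains of integer vectors with prescribed cross products. A result on lattice points of small discriminant allows the chains to be continued indefinitely.

## 1. Introduction

Let $\xi$ be a real number. We identify $P=(p_0,p_1,p_2)$ with the polynomial $p_0+p_1X+p_2X^2$, write $\|\cdot\|$ for the maximum norm, and set
$$\psi_\xi(H)=\min\{|P(\xi)| : P\in\mathbb Z^3,\ 0<\|P\|\le H\}.$$
For transcendental $\xi$, the *uniform exponent* $\hat\omega_2(\xi)$ is the supremum of the $\omega$ such that $\psi_\xi(H)\le H^{-\omega}$ for all large $H$. Dirichlet's theorem gives $\hat\omega_2\ge2$. Davenport and Schmidt [DS] proved $\hat\omega_2\le(3+\sqrt5)/2$, in a dual form, and Roy [Ro1] discovered that this bound is attained. The set of values of $\hat\omega_2$ is called its *spectrum*, and describing it is a basic problem of the subject [Bu, Problem 2.12]. We prove that it has nonempty interior.

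**Theorem 1.** *There is an absolute constant $\delta>0$ such that, for every $\omega\in[2,2+\delta]$, the set of transcendental $\xi$ with $\hat\omega_2(\xi)=\omega$ has Hausdorff dimension at least $\delta$. In particular, the spectrum of $\hat\omega_2$ contains $[2,2+\delta]$.*

The uniform exponent $\hat\lambda_2$ of simultaneous rational approximation to $\xi$ and $\xi^2$ satisfies Jarník's identity $\hat\lambda_2=1-1/\hat\omega_2$ [Bu, Theorem 3.3]. Its spectrum therefore contains an interval with left endpoint $1/2$.

Bugeaud and Laurent [BL] showed that the spectrum is uncountable by computing $\hat\omega_2$ at Sturmian continued fractions. Roy [Ro2] then showed that it is dense in $[2,(3+\sqrt5)/2]$. Further examples are due to Fischler [Fi] and Poëls [Po1], [Po2]; the introduction of [PR] surveys these families. All of them come from recurrences governed by the combinatorics of words. As far as we know, it was open whether the spectrum contains an interval, or even has positive measure. Our $\delta$ is effective but very small, and we do not determine the whole spectrum.

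For points of the plane not confined to a curve, the corresponding dimension problems are studied in [Ch2] and [BCC]. The general construction of singular vectors on submanifolds in [KMW] needs dimension at least two. Moshchevitin [Mo] has recently found singular vectors on the graphs of rational polynomials of degree at least three.

We shall prescribe more than the exponent. Call a function $\varphi:[1,\infty)\to(0,1/3]$ *admissible* if $\varphi(H)$ is nonincreasing and $H^\delta\varphi(H)$ is nondecreasing.

**Theorem 2.** *If $\varphi$ is admissible, the set of $\xi\in[0,1]$ such that*
$$\limsup_{H\to\infty}\frac{H^2\psi_\xi(H)}{\varphi(H)}=1\tag{1}$$
*has Hausdorff dimension at least $\delta$.*

*Proof of Theorem 1.* Apply Theorem 2 with $\varphi(H)=H^{2-\omega}/3$ and discard the countably many algebraic numbers. ∎

Taking $\varphi$ constant, we also see that every number in $(0,1/3]$ occurs as the Dirichlet constant $\limsup H^2\psi_\xi(H)$ of a point of the parabola. For unrestricted linear forms, compare [Sc].

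Theorem 2 reduces to the construction of sequences of integer vectors. Throughout, $\Xi=(1,\xi,\xi^2)$, so that $P(\xi)=P\cdot\Xi$.

**Lemma 1.1** (Cross products condition). *Let $\varphi$ be admissible and $\xi\in[0,1]$. Let $(x_j)$ be primitive vectors in $\mathbb Z^3$ with first coordinates $q_j\ge2$. Put $P_j=x_j\times x_{j+1}$ and $S_j=x_j\times\Xi$, and assume*
$$q_{j+1}\ge q_j^{1.95},\qquad q_j^{-1}\ll\|S_j\|\ll q_j^{-3/4},\qquad q_j^{0.9}\le\|P_j\|\le q_{j+1}^{0.52}.\tag{2}$$
*Suppose that*
$$\|P_j\|\,\|S_j\|\le(1+o(1))\,\varphi(\|P_j\|),\tag{3}$$
*with asymptotic equality along a subsequence on which $P_j$ is primitive. Then (1) holds.*

We produce such sequences by the method that Cheung [Ch1] devised for nonergodic directions of billiards. He builds a tree of vectors in which the cross product of parent and child is controlled. He finds many children by counting primitive lattice points, and he works only with "normal" vectors, whose Diophantine behaviour is passed on to the next generation.

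Two further ingredients are borrowed. The integrality of the form
$$\Delta(y_0,y_1,y_2)=y_0y_2-y_1^2$$
is the basic tool of [DS]. The reflection in §2.2 is, up to a scalar, the operation $(x,y)\mapsto xy^{-1}x$ on symmetric matrices that underlies [Ro1] and [Fi].

*Lattice points of small discriminant.* Our vectors have a discriminant $|\Delta(x_j)|$ which is at most a small power of $q_j$. A step with equality in (3) may raise that power, and the main difficulty is to lower it again. For this we use the following fact.

**Theorem 3.** *Let $\Lambda\subset\mathbb R^3$ be a lattice of covolume $1$ on which $\Delta$ takes integer values, and let $T\ge32$. Suppose that $\Delta$ vanishes at no nonzero point $(a,b,c)\in\Lambda$ with*
$$|a|\le T^{18},\qquad |b|\le T^{-7},\qquad |c|\le T^{-5}.\tag{4}$$
*Then $\Lambda$ has a primitive vector $(a,b,c)$ with*
$$|a|\le T^{18},\qquad \max(b^2,c^2)\le T^{-5}|c|,\qquad 1\le|\Delta(a,b,c)|\le3000\,T^9.$$

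*Remark.* A single application of Minkowski's theorem gives $T^{10}$ in place of $T^9$. In the application $T^5$ is about the discriminant of the parent, and heights are roughly squared at each step. The exponent $10$ would therefore gain nothing.

*Outline.* Section 2 proves Lemma 1.1, defines children, and estimates the dimension of a Cantor set built from them. Section 3 constructs the children and completes the proof of Theorem 2, assuming Theorem 3. The latter is proved in Section 4.

*Conventions.* We take $\eta=3^{-64}$ and $\delta=\eta^2$, and fix an admissible $\varphi$. From §2.2 on, implied constants are absolute, and all heights $q$ exceed a sufficiently large threshold $q_*$ that depends only on $\varphi$.

## 2. Cantor set of numbers with prescribed approximation

### 2.1. Polynomials determined by a chain

For $A,B\in\mathbb R^3$ we have
$$(A\times B)\times\Xi=A(\xi)B-B(\xi)A.\tag{5}$$
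If $x$ has first coordinate $q$, the last two coordinates of $x-q\Xi$ are, up to sign, coordinates of $x\times\Xi$. Hence
$$|Q\cdot x-qQ(\xi)|\le2\|Q\|\,\|x\times\Xi\|\qquad(Q\in\mathbb R^3).\tag{6}$$

*Proof of Lemma 1.1.* Drop the index $j$ and write $q'=q_{j+1}$. Since $P\cdot x_{j+1}=0$, (6) and (2) give
$$|P(\xi)|\ll\|P\|\,q'^{-7/4}\le q'^{-1.23}.\tag{7}$$

We first bound $\psi_\xi(H)$ from above for $q^{0.55}\le H\le q'^{0.55}$. These ranges cover all large $H$. If $H\ge\|P\|$, then (7) gives $\psi_\xi(H)\ll H^{-2.2}=o(\varphi(H)H^{-2})$.

Suppose $H\le\|P\|$. Put $U=(S\times x)/(S\cdot S)$. Then $S,U$ form a basis of the plane $x^\perp$, with
$$S(\xi)=0,\qquad U(\xi)=1,\qquad \|U\|\ll q/\|S\|.$$
Every $Q\in x^\perp$ can thus be written as $Q=\alpha(Q)S+Q(\xi)U$ with $\alpha$ linear. As $x$ is primitive, $x^\perp\cap\mathbb Z^3$ has a basis $A,B$ with $A\times B=x$. Applying $\alpha$ to (5) gives $A(\xi)\alpha(B)-B(\xi)\alpha(A)=1$. By Minkowski's theorem on linear forms, for each $Y>0$ there is a nonzero $Q\in x^\perp\cap\mathbb Z^3$ with
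$$|\alpha(Q)|\le Y/\|S\|,\qquad |Q(\xi)|\le\|S\|/Y.$$
It satisfies $\|Q\|\le Y+O(q/Y)$. Since $H\ge q^{0.55}$, we can choose $Y=(1-o(1))H$ so that $\|Q\|\le H$. Then (3) gives
$$H^2\psi_\xi(H)\le(1+o(1))H\|S\|\le(1+o(1))\varphi(\|P\|)\le(1+o(1))\varphi(H).$$

For the lower bound, let $j$ run through the given subsequence and take $H=\|P\|-1$. Let $Q\in\mathbb Z^3$ satisfy $0<\|Q\|\le H$ and $|Q(\xi)|\le\|S\|/\|P\|$. By (6), (2) and (3), $|Q\cdot x|\le 2/3+o(1)$, so $Q\cdot x=0$. Since $P$ is primitive, $Q$ is not proportional to $P$. Hence $Q\times P$ is a nonzero integer multiple of $x$, and (5) gives
$$\|S\|\le|Q(\xi)|\,\|P\|+|P(\xi)|\,\|P\|.$$
By (7) and (2), the last term is $O(q'^{-0.71})=o(\|S\|)$. It follows that $\psi_\xi(H)\ge(1-o(1))\|S\|/\|P\|$, and so $H^2\psi_\xi(H)\ge(1-o(1))\varphi(H)$. ∎

### 2.2. Nodes and their children

In this subsection, subscripts denote coordinates. To a vector $x=(x_0,x_1,x_2)\in\mathbb Z^3$ with $x_0>0$ we attach its *height*, *slope*, *discriminant* and *interval*:
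$$q(x)=x_0,\qquad s(x)=x_1/x_0,\qquad D(x)=|\Delta(x)|,\qquad I(x)=\{\xi:|\xi-s(x)|\le q(x)^{-7/4}\}.$$
We also let $h(x)$ be the least norm of a nonzero integer vector orthogonal to $x$.

*Definition 2.1* (Nodes). A *node* is a primitive vector $x$ with $q(x)\ge q_*$, $I(x)\subset[0,1]$ and $1\le D(x)\le q(x)^{22\eta}$.

Fix a node $x$. Write $q,s,D$ for its invariants, and put $d=\Delta(x)=\pm D$. The linear map
$$y\mapsto y^s=(y_0,\ y_1-sy_0,\ y_2-2sy_1+s^2y_0)$$
has determinant $1$ and preserves $\Delta$. It sends $x$ to $(q,0,d/q)$, and it sends $(1,X,X^2)$ to $(1,u,u^2)$, where $u=X-s$.

Let $B(x,y)=x_0y_2+x_2y_0-2x_1y_1$ be the polar form of $\Delta$. The reflection
$$R(y)=\frac{B(x,y)}{d}\,x-y$$
fixes $x$, preserves $\Delta$, and satisfies $d\,R(\mathbb Z^3)\subset\mathbb Z^3$. We call $(a,b,c)=R(z)^s$ the *reflected coordinates* of $z$. A direct computation gives
$$z^s=\Big(\frac{q^2c}{d},\ -b,\ \frac{da}{q^2}\Big).\tag{8}$$
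The reflected coordinates of the points of $\mathbb Z^3$ form a lattice $\Lambda_x$ of covolume $1$, and $ac-b^2=\Delta(z)$. If $z_0>0$, then (8) gives
$$q(z)=\frac{q^2|c|}{D},\qquad s(z)=s-\frac{d}{q^2}\cdot\frac bc.\tag{9}$$

As a polynomial, $x\times z$ is $\det(x,z,(1,X,X^2))$. Computing this determinant after applying $y\mapsto y^s$, we find
$$x\times z=-qb\,u^2+\Big(qc-\frac{da}{q}\Big)u+\frac{db}{q}.\tag{10}$$
In the same way, $x\times\Xi=(X-\xi)\big(q(\xi-s)u+d/q\big)$. Thus, for $\xi\in[0,1]$,
$$\|x\times\Xi\|\asymp q|\xi-s|+D/q.\tag{11}$$

When $c\ne0$ we put
$$\mu(z)=\max(|b|,|c|),\qquad m(z)=\mu(z)^2/|c|.$$
Note that $\mu(z)\le m(z)$.

*Definition 2.2* (Children of a node). A primitive vector $z$ with $z_0>0$ is a *child* of $x$ if
$$|a|\le q^{100\eta},\qquad |c|\ge q^{-100\eta},\qquad m(z)\le q^\eta.$$

**Lemma 2.3** (Size of a child). *Let $z$ be a child of $x$, let $q'=q(z)$, and let $\xi\in I(z)$.*

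(i) *We have $q^{1.95}\le q'\le q^{2+\eta}$, $I(z)\subset I(x)$ and $q'|\xi-s|\le2q^\eta$.*

(ii) *We have*
$$\|x\times z\|\asymp q\mu(z),\qquad \|x\times\Xi\|\asymp\frac{D\mu(z)}{q|c|},\qquad \|x\times z\|\,\|x\times\Xi\|\asymp D\,m(z).$$
*In particular, $q^{0.9}\le\|x\times z\|\le q'^{0.52}$.*

(iii) *We have $h(z)\ge\min(h(x),q^{0.9})$. If $x\times z$ is primitive, then $h(z)\ge q^{0.9}$.*

*Proof.* The bounds on $q'$ follow from (9). So do the relations $|s(z)-s|\le q^{123\eta-2}$ and $q'|s(z)-s|=|b|\le q^\eta$. The radius of $I(z)$ is $q'^{-7/4}\le q^{-3.4}$, and (i) follows.

In (10) the terms $da/q$ and $db/q$ are negligible compared with $q|c|\ge q^{1-100\eta}$. This gives the estimate for $\|x\times z\|$. The estimate for $\|x\times\Xi\|$ follows from (9), (11) and $|\xi-s(z)|\le q^{-3.4}$. This proves (ii).

For (iii), let $P$ be a primitive vector proportional to $x\times z$, and let $Q\neq0$ be an integer vector orthogonal to $z$. If $Q$ is a multiple of $P$, then $\|Q\|\ge\|P\|$. Here $\|P\|\ge h(x)$ always, and $\|P\|\ge q^{0.9}$ when $x\times z$ is primitive. If $Q$ is not a multiple of $P$, then $Q\times P$ is a nonzero integer multiple of $z$. In that case $2\|Q\|\,\|P\|\ge q'$, and $\|P\|\ll q^{1+\eta}$ gives $\|Q\|\ge q^{0.9}$. ∎

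We need two kinds of children. For a child $z$ and $\xi\in I(z)$, consider the ratio
$$\rho=\frac{\|x\times z\|\,\|x\times\Xi\|}{\varphi(\|x\times z\|)}.$$
We call $z$ *slack* if $\rho\le1$ for all $\xi\in I(z)$. We call $z$ *exact* if $x\times z$ is primitive and $|\rho-1|\le(\log q)^{-1/2}$ for all $\xi\in I(z)$.

### 2.3. Estimate of the Hausdorff dimension

**Proposition 2.4** (Many exact children give positive dimension). *Suppose there is a nonempty family $\mathcal B$ of nodes such that every $x\in\mathcal B$ has at least $q(x)^{2\eta}$ exact children with the following properties.*

(i) *They are nodes, and their intervals are at distance at least $q(x)^{-4}$ from one another.*

(ii) *Each of them is followed by a chain of $59$ nodes, each a slack child of the one before, whose last term lies in $\mathcal B$.*

*Then the set of $\xi\in[0,1]$ satisfying (1) has Hausdorff dimension at least $\delta$.*

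*Proof.* Fix one chain for each of these children, and call the last terms of the chains the *successors* of $x$. Starting from one element of $\mathcal B$ and passing repeatedly to successors, we obtain a tree. By Lemma 2.3(i), its intervals are nested and define a Cantor set $C$.

A point $\xi\in C$ lies in the intervals of an infinite sequence of nodes, each a slack or exact child of the one before. Infinitely many of them are exact. Condition (2) follows from Lemma 2.3 and (11). Lemma 1.1 therefore shows that $\xi$ satisfies (1).

Define a probability measure $\nu$ on $C$ by dividing the mass of each vertex equally among its successors. If $x'$ is a successor of $x$, then $q(x')\le q(x)^{3^{60}}$. Hence
$$\nu(I(x'))\le q(x)^{-2\eta}\le q(x')^{-4\delta}.$$
In particular $\nu$ has no atoms.

Let $J$ be a short interval containing at least two points of $C$, and let $x'$ be the deepest vertex with $J\cap C\subset I(x')$. Then $J$ meets the intervals of two successors of $x'$, so $|J|\ge q(x')^{-4}$. As $J$ is short, $x'$ is not the root, and therefore $\nu(J)\le|J|^\delta$. The mass distribution principle [Fa, §4.1] gives $\dim_H C\ge\delta$. ∎

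## 3. Diophantine condition

Zeros of $\Delta$ in $\Lambda_x$ correspond to rational numbers. To apply Theorem 3, we must exclude very good rational approximations to the slope of $x$. For $Y\ge1$ put
$$\lambda_\xi(Y)=\min_{(r,p)\in\mathbb Z^2\setminus\{0\}}\max\big(|r|/Y,\ Y|p-r\xi|\big).$$

*Definition 3.1* (Normal nodes). A node $x$ of height $q$ is *normal* if
$$\lambda_\xi(Y)\ge\tfrac13\min(q,Y^5)^{-25\eta}\qquad\text{for all }\xi\in I(x)\text{ and }1\le Y\le\sqrt q.$$

Let $\mathcal B$ be the family of normal nodes $x$ with $D(x)\le q(x)^\eta$ and $h(x)\ge q(x)^{60\eta}$.

**Proposition 3.2** (Enough exact children). *Every $x\in\mathcal B$ has at least $q(x)^{2\eta}$ exact children $z$ with $1\le D(z)\le q(z)^{20\eta}$, whose intervals are at distance at least $q(x)^{-4}$ from one another.*

We also need three lemmas.

**Lemma 3.3** (The tree has a root). *The family $\mathcal B$ is nonempty.*

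**Lemma 3.4** (Normality is inherited). *A node which is a child of a normal node is normal.*

**Lemma 3.5** (Lowering the discriminant). *Let $x$ be a normal node with $D(x)\le q(x)^\theta$, where $\eta\le\theta\le22\eta$. Then $x$ has a slack child $z$ with $1\le D(z)\le q(z)^{0.95\theta}$.*

*Proof of Theorem 2 assuming Proposition 3.2 and these lemmas.* We check the hypothesis of Proposition 2.4. The family $\mathcal B$ is nonempty by Lemma 3.3. Let $x\in\mathcal B$ have height $q$, and let $z$ be one of the children given by Proposition 3.2. Then $z$ is a normal node by Lemmas 2.3(i) and 3.4.

Since $20(0.95)^{58}>1>20(0.95)^{59}$, we may apply Lemmas 3.5 and 3.4 a further $59$ times, starting from $z$. We reach a normal node $x'$ with $D(x')\le q(x')^\eta$. By Lemma 2.3,
$$h(x')\ge q^{0.9}\qquad\text{and}\qquad q(x')\le q^{3^{60}}.$$
As $0.9\cdot3^{-60}>60\eta$, this shows $x'\in\mathcal B$. ∎

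### 3.1. Existence and inheritance of normality

*Proof of Lemma 3.3.* For large $k$, define $x=(x_0,x_1,x_2)$ by
$$\begin{pmatrix}x_0&x_1\\x_1&x_2\end{pmatrix}=\begin{pmatrix}1&1\\1&0\end{pmatrix}^{k}\begin{pmatrix}2&1\\1&0\end{pmatrix}^{2k}\begin{pmatrix}1&1\\1&0\end{pmatrix}^{k}.$$
Then $\Delta(x)=1$ and $4^k\le q\le36^k$. The slope $s$ is the continued fraction $[0;1,\dots,1,2,\dots,2,1,\dots,1]$, with blocks of lengths $k,2k,k$. Thus $x$ is a node.

The partial quotients of $s$ are at most $2$, so $r|p-rs|\ge1/4$ for all integers $p$ and $1\le r<q$. Hence $r|p-r\xi|\ge1/9$ for $\xi\in I(x)$ and $1\le r\le\sqrt q$. This gives $\lambda_\xi(Y)\ge1/3$ for $1\le Y\le\sqrt q$, so $x$ is normal.

Let $g=(\sqrt5-1)/2$. The partial quotients of $s$ and $g$ first differ in position $k+1$. Therefore $|s-g|\asymp g^{2k}$, and
$$q^{-1}\ll|s-g|\ll q^{-1/4}.$$
Let $P\ne0$ be an integer vector orthogonal to $x$. Since $x=q(1,s,s^2)+(0,0,1/q)$, we have $|P(s)|\le\|P\|q^{-2}$.

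If $P(g)=0$, then $P$ is a multiple of $X^2+X-1$, so $|P(s)|\gg\|P\|/q$, a contradiction. Hence $P(g)$ is a nonzero algebraic integer whose conjugate is $O(\|P\|)$. It follows that
$$\|P\|^{-1}\ll|P(g)|\ll\|P\|q^{-1/4}.$$
Thus $h(x)\gg q^{1/8}$, and $x\in\mathcal B$. ∎

*Proof of Lemma 3.4.* Let $z$ be a child of the normal node $x$, let $q'=q(z)$, and let $\xi\in I(z)\subset I(x)$. For $Y\le\sqrt q$ the required bound follows from the normality of $x$. Suppose $\sqrt q<Y\le\sqrt{q'}$. Then $Y^5>q'$, so we must show that $\lambda:=\lambda_\xi(Y)\ge q'^{-25\eta}/3$.

Let $(r,p)$ attain the minimum $\lambda$, and put
$$\tilde r=x_0p-x_1r,\qquad \tilde p=x_1p-x_2r.$$
This integer pair is nonzero because $d\ne0$. With $\sigma=\xi-s$, we have
$$\tilde r=q\big((p-r\xi)+r\sigma\big),\qquad \tilde p-\tilde r\xi=-\frac{dr}{q}-\sigma\tilde r.$$
Lemma 2.3(i) gives $Y^2|\sigma|\le2q^\eta$. Also $|\sigma|\le q^{-7/4}$ and $Y^2>q$. Hence
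$$|\tilde r|\le3q^\eta\lambda\,\frac qY,\qquad |\tilde p-\tilde r\xi|\le2D\lambda\,\frac Yq.$$

Put $\tilde Y=\max(1,q/Y)$, so that $1\le\tilde Y\le\sqrt q$. Since $Y/q\le q^\eta$ and $D\le q^{22\eta}$, we obtain $\lambda_\xi(\tilde Y)\le3q^{23\eta}\lambda$. The normality of $x$ now gives
$$\lambda\ge\tfrac19q^{-48\eta}\ge\tfrac13q'^{-25\eta},$$
where the last step uses $q'^{25}\ge q^{48.75}$. ∎

### 3.2. Normal nodes have slack children

**Lemma 3.6** (A child of small discriminant). *Let $x$ be a normal node, and suppose that $q^{\eta/5}\le T\le q^{5\eta}$ and $D<T^5$. Then $x$ has a child $z$ with*
$$|a|\le T^{18},\qquad |c|\ge\tfrac12T^{-18},\qquad m(z)\le T^{-5},\qquad 1\le D(z)\le3000\,T^9.$$

*Proof.* We verify the hypothesis of Theorem 3 for $\Lambda_x$. Suppose that $w\in\Lambda_x$ is nonzero, satisfies (4), and has $\Delta(w)=0$. Since $d\,R(\mathbb Z^3)\subset\mathbb Z^3$, we have $dw=y^s$ for a nonzero $y\in\mathbb Z^3$ with $\Delta(y)=0$.

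Such a vector has the form $y=n(r^2,rp,p^2)$ with integers $n\ne0$ and $(r,p)\ne(0,0)$. Then $y^s=n(r^2,rf,f^2)$, where $f=p-rs$. From (4) and $D<T^5$ we get
$$r^2\le T^{23},\qquad |rf|\le T^{-2},\qquad f^2<1.$$
The last inequality forces $r\ne0$. Take $Y=T|r|$, so that $1\le Y\le T^{13}\le\sqrt q$. The pair $(r,p)$ shows that $\lambda_s(Y)\le1/T$. Normality gives $\lambda_s(Y)\ge T^{-1625\eta}/3$, which is a contradiction for large $q$.

Theorem 3 now provides a primitive $z\in\mathbb Z^3$ with the stated bounds on $a$, $m(z)$ and $D(z)$. Since $|b|\le T^{-5}$ and $|ac-b^2|\ge1$, we have $|ac|\ge1/2$, which gives the bound on $c$. After a change of sign $z_0>0$, and then $z$ is a child. ∎

*Proof of Lemma 3.5.* Apply Lemma 3.6 with $T^5=q^{1.02\theta}$. The resulting child satisfies
$$D(z)\le3000\,q^{1.836\theta}\le q(z)^{0.95\theta},$$
because $q(z)\ge q^{1.95}$ and $1.95\cdot0.95>1.85$. For $\xi\in I(z)$, Lemma 2.3(ii) gives
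$$\|x\times z\|\,\|x\times\Xi\|\ll DT^{-5}\le q^{-\eta/50}.$$
On the other hand, $\varphi(\|x\times z\|)\ge\varphi(1)q^{-2\delta}$. Since $2\delta<\eta/50$, the child is slack. ∎

### 3.3. Nodes in $\mathcal B$ have enough exact children

The exact children will lie in an arithmetic progression of integer vectors. Moving along the progression adjusts the size of the cross product with $x$, and a sieve makes that cross product primitive.

*Proof of Proposition 3.2.*

**The progression.** Let $z$ be the child given by Lemma 3.6 with $T=q^\eta$. Write $(a,b,c)$ for its reflected coordinates, and $\mu=\mu(z)$, $m=m(z)$. Then
$$|a|\le q^{18\eta},\qquad \tfrac12q^{-18\eta}\le|c|\le\mu\le m\le q^{-5\eta}.\tag{12}$$
By Minkowski's theorem there is a nonzero $z'\in\mathbb Z^3$ whose reflected coordinates satisfy
$$|a'|\le q^{38\eta},\qquad |b'|,|c'|\le q^{-19\eta}.\tag{13}$$
Since $z$ is primitive and $|c'|<|c|$, the vectors $z$ and $z'$ are independent.

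We claim that $x$ does not lie in their span. Otherwise $x=R(x)$ would lie in the span of the independent integer vectors $d\,R(z)$ and $d\,R(z')$. These have norms $O(q^{19\eta})$ and $O(q^{39\eta})$. Their cross product would give $h(x)\ll q^{58\eta}$, contrary to $x\in\mathcal B$.

Complete $z$ to a basis $z,z''$ of $\mathbb Z^3\cap(\mathbb Rz+\mathbb Rz')$. We may take $z''=\alpha z+\beta z'$ with $|\alpha|,|\beta|\le1$. The vector $z\times z''$ is primitive, and so is each of the vectors
$$z_t=z''+tz\qquad(t\in\mathbb Z).$$
By the claim, $N=\det(x,z,z'')$ is a nonzero integer. The reflected coordinates of $x$ are $(q,0,d/q)$. Writing $(a'',b'',c'')$ for those of $z''$, we have
$$\pm N=q(bc''-b''c)+\frac dq(ab''-a''b).$$
The second term is less than $1/2$ in absolute value. Hence
$$|N|\ll q,\qquad |bc''-b''c|\ge\frac1{2q}.\tag{14}$$

**The range of $t$.** Let $S_*$ be the value of $x\times\Xi$ at $\xi=s(z)$. By (11), $q^{-1}\ll\|S_*\|\ll q^{-3/4}$. An admissible function is continuous, so there is a unique $H_*\ge1$ with
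$$H_*\|S_*\|=\varphi(H_*),$$
and $H_*\ll q$. Put $K=H_*/\|x\times z\|$. By Lemma 2.3(ii), $K\asymp\varphi(H_*)/(Dm)$. Using (12), $D\le q^\eta$ and $\varphi(H_*)\ge\varphi(1)H_*^{-\delta}$, we get
$$q^{3\eta}\le K\ll q^{18\eta},\qquad Km\ll1.$$

From now on $t$ is an integer in $[K,K+K/\log q]$. By (12) and (13), the reflected coordinates of $z_t$ satisfy
$$a_t\ll q^{38\eta},\qquad b_t=tb+O(\mu),\qquad c_t=tc+O(|c|).\tag{15}$$
In particular $c_t$ has the sign of $c$, and $m(z_t)\asymp Km\ll1$. Thus $z_t$ is a child of $x$. Moreover $D(z_t)\ll q^{38\eta}$, so $D(z_t)\le q(z_t)^{20\eta}$.

**The size of the cross products.** By (10), (12) and (13), $\|x\times z'\|\ll\|x\times z\|$. Therefore
$$\|x\times z_t\|=(t+O(1))\|x\times z\|=H_*\big(1+O(1/\log q)\big).$$
By admissibility, $\varphi(\|x\times z_t\|)=\varphi(H_*)(1+O(1/\log q))$.

From (15) we get $b_t/c_t=b/c+O(\mu/(t|c|))$. So, for $\xi\in I(z_t)$, (9) and Lemma 2.3 give
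$$\|x\times\Xi-S_*\|\ll q|\xi-s(z)|\ll\frac{D\mu}{tq|c|}+q^{-2.4}\ll\frac{\|S_*\|}{t}.$$
Hence the ratio $\rho$ attached to $z_t$ is $1+O(1/\log q)$ on $I(z_t)$. It follows that $z_t$ is exact whenever $x\times z_t$ is primitive.

**Primitivity.** Suppose a prime $p$ divides $x\times z_t$. Then $p$ divides $N=\det(x,z,z_t)$. Also, since $x$ is primitive, $z_t$ is a multiple of $x$ modulo $p$. If the same holds for $t'$, then
$$(t-t')\,z\times z''=z_t\times z_{t'}\equiv0\pmod p,$$
so $t\equiv t'\pmod p$. Thus only primes dividing $N$ matter, and each of them excludes at most one residue class of $t$.

Let $\ell$ be the number of these primes. By inclusion and exclusion, $x\times z_t$ is primitive for at least
$$\frac{K}{\log q}\prod_{p\mid N}\Big(1-\frac1p\Big)-2^\ell\ \ge\ \frac{K}{2^\ell\log q}-2^\ell$$
values of $t$ in our range. By (14) and the divisor bound, $2^\ell\le q^{\eta/2}$.

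Finally, $\Delta(z_t)$ is a quadratic polynomial in $t$ with leading coefficient $\Delta(z)\ne0$, so it vanishes at most twice. Since $K\ge q^{3\eta}$, at least $q^{2\eta}$ values of $t$ give exact children with $D(z_t)\ge1$.

**Gaps.** For $t\ne t'$ in our range, (9), (14) and $c_t,c_{t'}\ll1$ give
$$|s(z_t)-s(z_{t'})|=\frac{D}{q^2}\cdot\frac{|t-t'|\,|bc''-b''c|}{|c_tc_{t'}|}\gg q^{-3}.$$
The intervals $I(z_t)$ have radius at most $q^{-3.4}$, so they are at distance at least $q^{-4}$ from one another. ∎

## 4. Lattice points of small discriminant

*Proof of Theorem 3.* Call a nonzero lattice point $(a,b,c)$ in the box (4) *good* if $b^2\le T^{-5}|c|$. A good point also satisfies $c^2\le T^{-5}|c|$. Dividing a lattice point by its content preserves goodness and does not increase $|\Delta|$. It is therefore enough to find a good point with $|\Delta|\le3000\,T^9$.

By hypothesis, every nonzero lattice point in (4) has $|ac-b^2|\ge1$, and consequently
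$$|ac|>1/2.\tag{16}$$
Minkowski's theorem gives nonzero points $v_i=(a_i,b_i,c_i)\in\Lambda$, $i=1,2$, with $v_1$ primitive, such that
$$|a_1|\le T^{14},\qquad |b_1|\le T^{-9},\qquad |c_1|\le T^{-5},$$
$$|a_2|\le\tfrac12T^{13},\qquad |b_2|\le2T^{-8},\qquad |c_2|\le T^{-5}.$$
Both lie in (4) and have $|\Delta|\le T^9+1$. If either is good, we are done.

Otherwise $|c_i|<T^5b_i^2$ for $i=1,2$, so that
$$|c_1|<T^{-13},\qquad |c_2|<4T^{-11}.$$
By (16), $|a_1|>T^{13}/2\ge|a_2|$. As $v_1$ is primitive, $v_1$ and $v_2$ are independent.

Put $M=16T^3$. Apply Dirichlet's theorem to whichever of $b_1/b_2$ and $b_2/b_1$ has absolute value at most $1$. We obtain integers $k_1,k_2$, not both zero, with
$$|k_1|,|k_2|\le M,\qquad |k_1b_1+k_2b_2|\le 2T^{-8}/M.$$
The point $(a,b,c)=k_1v_1+k_2v_2$ is nonzero and satisfies
$$|a|\le32\,T^{17},\qquad |b|\le\tfrac18T^{-11},\qquad |c|\le80\,T^{-8}.$$
It lies in (4) because $T\ge32$. Now (16) gives $|c|>T^{-17}/64$, whence
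$$b^2\le T^{-22}/64<T^{-5}|c|.$$
This point is good, and $|\Delta(a,b,c)|\le2560\,T^9+1\le3000\,T^9$. ∎
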